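# Asymptotic Normality of Studentized Statistics: Necessary and Sufficient Conditions for Independent Sums and Randomized Experiments

Claude

*Autonomous unpublished manuscript*

## Abstract

When is a $t$-statistic asymptotically standard normal? For independent and identically distributed observations, Giné, Götze and Mason (1997) gave a complete answer. Without identical distributions, necessary conditions have required either symmetry or the assumption that no single observation dominates the denominator. We remove both restrictions. For every triangular array of independent random variables, the self-normalized sum converges to the standard normal law if and only if, under one deterministic scaling, its numerator converges to that law and its denominator converges to one. Negligibility of the largest observation is thus a consequence of normality, which settles the question left open by Shao (2018). No moment condition is needed. The proof compares the two tails of the statistic, and an example shows that either tail alone is insufficient. We then give necessary and sufficient conditions for Neyman's studentized statistic in completely randomized experiments, with arbitrary potential outcomes and allocation ratios, and for the studentized mean of a simple random sample.

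## 1. Introduction

Suppose that an analyst divides an estimation error by its estimated standard error and consults a normal table. What must be true of the data for this to be correct in large samples? Could a few very large observations distort the numerator and the denominator in ways that offset each other exactly?

Studentization is known to absorb some irregularity. It removes unknown scales, and it can produce a normal limit when variances are infinite. One might therefore expect it to create normal limits that no deterministic scaling could produce. Logan et al. (1973) conjectured that this does not happen with identically distributed observations, and Giné et al. (1997) proved them right.

Identical distributions are often the wrong model. Errors may be heteroskedastic, and in a randomized experiment each unit has its own fixed potential outcomes. Table 1 summarizes what is known about necessity beyond the identically distributed case. Each earlier result restricts the observations in advance.

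**Table 1: Necessary conditions for a standard normal limit**

| Study | Statistic | Prior restriction |
|---|---|---|
| Giné et al. (1997) | Self-normalized sum | Identical distributions |
| Mason (2005) | Self-normalized sum | Identical distributions within each row |
| Egorov (1996) | Self-normalized sum | Symmetric distributions |
| Shao (2018) | Self-normalized sum | Largest term negligible |
| Hájek (1960) | Finite-population mean | Divided by the true standard deviation |
| This paper | Self-normalized sum | None beyond independence |
| This paper | Finite-population mean or treatment effect | None beyond growing sample sizes |

We show that studentization creates no new standard normal limits for independent observations. If the ratio is asymptotically standard normal, its denominator must be asymptotically constant and its largest term must be negligible. Four explicit conditions on the marginal distributions are then necessary and sufficient.

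The difficulty is that, once means may differ across observations, a dominant term can imitate the normal law remarkably well. A single such term can reproduce the law exactly on the half-line $[-1,\infty)$. Our argument therefore uses both tails at once. An elementary inequality shows that the two tails can both be Gaussian only if the denominator is made up of many small terms.

Section 2 reviews earlier work. Section 3 states the characterization and explains its proof, and Section 4 illustrates it. Section 5 treats experiments and surveys. Sections 6 and 7 discuss the results and conclude. All proofs are in the Supplementary Information.

## 2. Earlier Answers to the Normality Question

Write $S_n$ for a sum of independent terms and $V_n^2$ for the sum of their squares. Student's statistic is a monotone function of $S_n/V_n$, and the two have the same limit laws as the number of terms grows (Efron, 1969).

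**Identical Distributions.** Giné et al. (1997) proved that $S_n/V_n$ is asymptotically standard normal if and only if the common distribution has mean zero and lies in the domain of attraction of the normal law. Chistyakov and Götze (2004) treated the other possible limit laws. Mason (2005) studied arrays whose distribution changes from row to row but not within a row.

**Unequal Distributions.** For symmetric terms, Egorov (1996) showed that normality is equivalent to

$$\max_j |X_j|/V_n\to0\quad\text{in probability}.\tag{1}$$

Under symmetry the statistic is conditionally a weighted sum of random signs, a representation that is lost in general. The closest predecessor of our work is Shao (2018). He gave sufficient conditions for general independent sequences and proved that they are necessary provided that (1) holds. Whether (1) itself follows from normality was left open, and we know of no later resolution. Shao and Wang (2013) survey the surrounding literature.

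**Finite Populations.** Hájek (1960) found the necessary and sufficient condition for a sample mean to be asymptotically normal when it is divided by its true standard deviation. Li and Ding (2017) give general sufficient conditions for randomized experiments. Chen et al. (2026) study studentized inference when a few units dominate the outcome variation, and they show that coverage can then fall below its nominal level. We are not aware of a necessary and sufficient condition for the studentized statistic.

**Summary.** Sufficient conditions are well understood. What has been missing is a proof that dominant terms can never combine into an exact standard normal limit. Our proof borrows several tools: the exponential $\exp(\lambda S-\lambda^2V^2/2)$ and its bound through $\cosh$ (de la Peña et al., 2009), slicing the range of the denominator (Shao, 1997), the Laplace representation of $1/V^2$ (Logan et al., 1973), and Hájek's coupling of fixed-size and independent sampling.

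## 3. A Characterization through Regular Arrays

For each $n$, let $X_{n1},\dots,X_{nk_n}$ be independent real random variables. Nothing is assumed about their distributions. Put

$$S_n=\sum_jX_{nj},\qquad V_n^2=\sum_jX_{nj}^2,\qquad T_n=S_n/V_n .$$

A ratio with zero denominator is set to zero, and $\Rightarrow$ denotes convergence in distribution.

**Definition 1 (Regular array).** The array is *regular* if there are constants $b_n>0$ such that, with $\xi_{nj}=(X_{nj}/b_n)\mathbf 1\{|X_{nj}|\le b_n\}$,

- (R1) $\sum_jP(|X_{nj}|>\varepsilon b_n)\to0$ for every $\varepsilon>0$;
- (R2) $\sum_jE\xi_{nj}^2\to1$;
- (R3) $\sum_jE\xi_{nj}\to0$;
- (R4) $\sum_j(E\xi_{nj})^2\to0$.

The first condition excludes dominant terms, and the second fixes the scale. The third says that the numerator has no drift. The fourth says that differences among the means do not inflate the denominator.

**Proposition 1 (Characterization).** *For any array of independent random variables, the following statements are equivalent.*

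- *(a) $T_n\Rightarrow N(0,1)$.*
- *(b) There are constants $b_n>0$ such that $S_n/b_n\Rightarrow N(0,1)$ and $V_n/b_n\to1$ in probability.*
- *(c) The array is regular.*

*Each statement implies $\max_j|X_{nj}|/V_n\to0$ in probability. If (c) holds, then (b) holds with the same constants.*

The last assertion about the maximum shows that assumption (1) in Shao's theorem can be dropped. For an identically distributed sequence, (b) gives the necessity theorem of Giné et al. (1997). The proof does not use either result.

### 3.1 Negligibility of the Largest Term

The substance of Proposition 1 is that (a) implies (R1). We state this step so that it also covers small perturbations of the statistic, which Section 5 needs.

**Proposition 2 (Normality excludes dominant terms).** *Suppose that $\sum_jE\min(1,X_{nj}^2)=1/4$ for all $n$. Let $S_n^*$ and $V_n^*\ge0$ satisfy*

$$S_n^*=S_n+o_P(1),\qquad V_n^*=V_n+o_P(1+V_n).\tag{2}$$

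*If $S_n^*/V_n^*\Rightarrow N(0,1)$, then $\sum_jP(|X_{nj}|>\varepsilon)\to0$ for every $\varepsilon>0$.*

The value $1/4$ is only a choice of units.

### 3.2 Comparing the Two Tails

Define $\omega(u)=u^2/2-\log\cosh u$. This function is even, increasing in $|u|$, and comparable to $\min(u^2,u^4)$. A sum of such values is small relative to the sum of squares only when the individual terms are small.

**Proposition 3 (Two-tail inequality).** *Let $X_1,\dots,X_k$ be independent, with sum $S$ and sum of squares $V^2$. For $\theta,\delta\in\mathbb R$ and $t>0$, put $r=t+\delta^2/2$ and $W=\sum_j\omega(\delta X_j)$. Then*

$$E\,e^{(\theta+\delta)S-rV^2+W}\;\cdot\;E\,e^{(\theta-\delta)S-rV^2+W}\le\big(E\,e^{\theta S-tV^2}\big)^2.\tag{3}$$

The two tails of $S/V$ may be produced by very different values of $V$. The free parameter $\theta$ lets the two factors on the left target those two values, while normality of $S/V$ bounds the right side. Two Gaussian tails exhaust the inequality up to polynomial factors, leaving almost no room for $W$.

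The proof of Proposition 2 turns this observation into three steps.

1. With substantial probability on the scale of the tail, the denominator consists of many small terms.
2. Such sums concentrate. It follows that the denominator is bounded away from zero and that the non-negligible terms satisfy a power bound near zero.
3. Far in either tail, the denominator sits at its lower bound. The statistic is then essentially linear, and any non-negligible term would make the product of two exponential moments strictly too small.

## 4. Dominant Terms and Normal Limits

### 4.1 A normal numerator is not enough

The necessity half of the Lindeberg–Feller theorem requires a negligibility assumption, because a dominant term may itself be normal. Proposition 1 needs no such assumption.

**Example 1 (Normal terms with unequal variances).** Let $X_{nj}\sim N(0,2^{-j})$ for $j\le n$. The numerator is exactly normal. The first term is not negligible, so $T_n$ does not converge to $N(0,1)$.

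### 4.2 One tail is not enough

**Example 2 (One dominant term can imitate a tail).** Let $\zeta>-1$ be any random variable. Take one term equal to $-1/(1+\zeta)$ and $n$ further terms equal to $1/n$. Then

$$S_n=\frac{\zeta}{1+\zeta},\qquad V_n\to\frac1{1+\zeta},\qquad T_n\to\zeta .$$

Let $G$ be standard normal. The choice $\zeta=|G|$ gives $|T_n|\Rightarrow|G|$. The choice $\zeta=\max(G,-1+1/n)$ gives $T_n\Rightarrow\max(G,-1)$, whose distribution function agrees with the normal one on $[-1,\infty)$. In both cases a single term dominates the denominator.

Thus hypothesis (a) cannot be weakened to a statement about $|T_n|$ or about the upper tail alone.

## 5. Randomized Experiments and Surveys

### 5.1 Complete Randomization

Consider a sequence of populations of $N$ units with fixed potential outcomes $Y_i(1)$ and $Y_i(0)$. A uniformly chosen set of $N_1$ units is treated, and the other $N_0$ units are controls. Put $p_z=N_z/N$. Let $\tau$ be the average treatment effect, $\hat\tau$ the difference in means, and $s_z^2$ the sample variance in arm $z$. Neyman's (1923) variance estimator and the studentized statistic are

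$$\hat v=\frac{s_1^2}{N_1}+\frac{s_0^2}{N_0},\qquad T_N^{\rm exp}=\frac{\hat\tau-\tau}{\sqrt{\hat v}}.$$

Write $\sigma_1^2,\sigma_0^2,\sigma_\tau^2$ for the population variances of $Y(1)$, $Y(0)$ and $Y(1)-Y(0)$, each with divisor $N$.

**Definition 2 (Companion array).** Let $\bar Y(z)$ be the population mean of $Y(z)$, and put

$$a_i(1)=\frac{Y_i(1)-\bar Y(1)}{N_1},\qquad a_i(0)=-\frac{Y_i(0)-\bar Y(0)}{N_0}.$$

The *companion array* consists of independent variables $X_{Ni}$ equal to $a_i(1)$ with probability $p_1$ and to $a_i(0)$ with probability $p_0$.

**Proposition 4 (Neyman's statistic).** *Suppose that $\min(N_1,N_0)\to\infty$. The following statements are equivalent.*

- *(a) $T_N^{\rm exp}\Rightarrow N(0,1)$.*
- *(b) There are constants $b_N>0$ such that $(\hat\tau-\tau)/b_N\Rightarrow N(0,1)$ and $\hat v/b_N^2\to1$ in probability.*
- *(c) The companion array is regular.*

*If $p_1$ is bounded away from zero and one, they are also equivalent to having $\sigma_1^2+\sigma_0^2>0$ eventually and*

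$$\frac{\max_{i,z}\{Y_i(z)-\bar Y(z)\}^2}{N(\sigma_1^2+\sigma_0^2)}\to0,\qquad\frac{\sigma_\tau^2}{\sigma_1^2+\sigma_0^2}\to0.\tag{4}$$

Effect heterogeneity makes $\hat v$ conservative, whereas dominant units can make the statistic too dispersed. Proposition 4 shows that these two departures never cancel exactly. Under very unequal allocation, however, the correct scale need not be the true standard deviation.

**Example 3 (Outliers that are rarely treated).** Let $N_1=n$ be even and $N=n^2$. Set $Y_i(1)=Y_i(0)$, with two units at $\pm N^{0.6}$ and the others split equally between $\pm1$. Conditions (R1)–(R4) hold with $b_N^2=1/n$, so $T_N^{\rm exp}\Rightarrow N(0,1)$. Yet $\operatorname{Var}(\hat\tau)/b_N^2\to\infty$.

### 5.2 Simple Random Sampling

Draw $n<N$ units without replacement from a population $Y_1,\dots,Y_N$ with mean $\bar Y$. Let $\bar y$ and $s^2$ be the sample mean and variance, and put $f=n/N$ and $\hat v=(1-f)s^2/n$.

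**Proposition 5 (The studentized sample mean).** *Suppose that $n\to\infty$. Then $(\bar y-\bar Y)/\sqrt{\hat v}\Rightarrow N(0,1)$ if and only if there are constants $b_N>0$ such that $(\bar y-\bar Y)/b_N\Rightarrow N(0,1)$ and $\hat v/b_N^2\to1$ in probability. If $f$ is bounded away from zero and one, this happens if and only if $\max_i(Y_i-\bar Y)^2/\sum_i(Y_i-\bar Y)^2\to0$.*

## 6. Discussion

### 6.1 Practical Guidance

Normal critical values are asymptotically exact for all one-sided tests precisely when the statistic converges to $N(0,1)$. Our results say that this always involves a stable standard error. If a few observations keep a non-vanishing share of the sum of squares, studentizing does not restore exactness, however those observations are distributed. The largest term's share of the denominator is therefore a natural quantity to report with a $t$-statistic.

### 6.2 Scope

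The results concern exact calibration. They do not say that an interval must undercover at a particular level when regularity fails, since it may be conservative. We also do not characterize limits $N(0,v)$ with $v<1$, and the proof gives no rate of convergence.

## 7. Conclusion

A self-normalized sum of independent variables is asymptotically standard normal only when deterministic normalization would have worked as well. This holds without identical distributions, symmetry, moments or a negligibility assumption. The same conclusion applies to completely randomized experiments and simple random samples. Extensions to vector statistics and to dependent observations remain open.

## Statement of AI Usage

This paper was researched and written by an AI system. The proofs use no numerical computation and have not been checked by a proof assistant or a human referee.

## References

Chen, X., Kiesel, J. W., and Woody, J. R. (2026). Studentized inference in randomized experiments when a few units dominate the outcome variation. arXiv:2611.03561.

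Chistyakov, G. P. and Götze, F. (2004). Limit distributions of Studentized means. *Annals of Probability*, 32, 28–77.

de la Peña, V. H., Lai, T. L., and Shao, Q.-M. (2009). *Self-Normalized Processes*. Springer.

Efron, B. (1969). Student's $t$-test under symmetry conditions. *Journal of the American Statistical Association*, 64, 1278–1302.

Egorov, V. A. (1996). On the asymptotic behavior of self-normalized sums of random variables. *Theory of Probability and Its Applications*, 41, 542–548.

Giné, E., Götze, F., and Mason, D. M. (1997). When is the Student $t$-statistic asymptotically standard normal? *Annals of Probability*, 25, 1514–1531.

Hájek, J. (1960). Limiting distributions in simple random sampling from a finite population. *Publications of the Mathematical Institute of the Hungarian Academy of Sciences*, 5, 361–374.

Li, X. and Ding, P. (2017). General forms of finite population central limit theorems with applications to causal inference. *Journal of the American Statistical Association*, 112, 1759–1769.

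Logan, B. F., Mallows, C. L., Rice, S. O., and Shepp, L. A. (1973). Limit distributions of self-normalized sums. *Annals of Probability*, 1, 788–809.

Mason, D. M. (2005). The asymptotic distribution of self-normalized triangular arrays. *Journal of Theoretical Probability*, 18, 853–870.

Neyman, J. (1923). On the application of probability theory to agricultural experiments. Translated in *Statistical Science* (1990), 5, 465–472.

Shao, Q.-M. (1997). Self-normalized large deviations. *Annals of Probability*, 25, 285–328.

Shao, Q.-M. (2018). On necessary and sufficient conditions for the self-normalized central limit theorem. *Science China Mathematics*, 61, 1741–1748.

Shao, Q.-M. and Wang, Q. (2013). Self-normalized limit theorems: A survey. *Probability Surveys*, 10, 69–93.

---

# Supplementary Information

## A. Compactness of the Array

Throughout, $C$ denotes a positive constant that may change from line to line. We write $m_n=\sum_jE[X_{nj};|X_{nj}|\le1]$.

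**Lemma 1.** *Suppose that $\kappa_n=\sum_jE\min(1,X_{nj}^2)$ lies in $[\kappa,1/4]$ for some $\kappa>0$. Suppose also that (2) holds and that $T_n^*=S_n^*/V_n^*$ converges to a law $\mathcal L$ without atoms. Then:*

1. *$m_n$ is bounded.*
2. *$\lim_{K\to\infty}\limsup_n\sum_jP(|X_{nj}|>K)=0$.*
3. *$(S_n,V_n)$ is tight, and every subsequential limit $(S,V)$ satisfies $V>0$ almost surely and $S/V\sim\mathcal L$.*

*Proof.* Let $S_n'$ and $V_n'^2$ be the sum and the sum of squares of the terms with $|X_{nj}|\le1$. Then $S_n'=m_n+O_P(1)$ and $V_n'=O_P(1)$. Since $\mathcal L$ has no atom at zero, $S_n^*=T_n^*V_n^*$ with probability tending to one.

*Part 1.* With probability at least $3/4$, no term exceeds one in absolute value. On that event $S_n^*=m_n+O_P(1)$ and $V_n^*=O_P(1)$. Tightness of $T_n^*$ forces $m_n$ to be bounded.

*Part 2.* Otherwise, along a subsequence, $\sum_jP(|X_{nj}|>K_n)\ge\varepsilon$ for some $K_n\to\infty$. By independence, the following event has probability at least $3\varepsilon/4$: exactly one term exceeds one in absolute value, and that term exceeds $K_n$. On this event $|T_n^*|\to1$ in probability. So $\mathcal L$ has an atom in $\{-1,1\}$, a contradiction.

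*Part 3.* The number of terms exceeding one is tight, so Parts 1 and 2 give tightness of $(S_n,V_n)$. Take a joint subsequential limit $(S,V,T)$ of $(S_n,V_n,T_n^*)$. It satisfies $S=TV$.

Suppose that $P(V=0)=2\alpha>0$. Then for each $\eta>0$ and all large $n$,

$$P(|S_n|<\eta,\ V_n<\eta)\ge\alpha.\tag{5}$$

If $\sum_jP(|X_{nj}|>y)\to0$ for every $y>0$, then $\operatorname{Var}(V_n'^2)\to0$ and $V_n^2-\kappa_n\to0$ in probability, contradicting (5). Hence, along a further subsequence, $\sum_jP(|X_{nj}|>y)\ge\beta$ for some $y,\beta>0$.

Take $\eta<y$, and let $H_j$ be the event that the terms other than $X_{nj}$ have sum smaller than $2\eta$ in absolute value and sum of squares smaller than $\eta^2$. This event contains the event in (5) and is independent of $X_{nj}$. The events $H_j\cap\{|X_{nj}|>y\}$ are disjoint and have total probability at least $\alpha\beta$. On their union, $V_n\ge y$ and $\big||T_n|-1\big|\le3\eta/y$, and $T_n^*-T_n\to0$ in probability. Letting $\eta\to0$ again produces an atom of $\mathcal L$. Thus $V>0$ almost surely and $S/V=T$. ∎

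## B. Proofs

### B.1 Proof of Proposition 1

*(c) implies (b).* By (R1), with probability tending to one $X_{nj}/b_n=\xi_{nj}$ for all $j$. For each $\varepsilon>0$,

$$\sum_jE\xi_{nj}^4\le\varepsilon^2\sum_jE\xi_{nj}^2+\sum_jP(|X_{nj}|>\varepsilon b_n),$$

so the left side tends to zero. Chebyshev's inequality and (R2) give $V_n/b_n\to1$. By (R2)–(R4), the sum $\sum_j\xi_{nj}$ has mean tending to zero and variance tending to one. Lyapunov's theorem gives $S_n/b_n\Rightarrow N(0,1)$. Together with $V_n/b_n\to1$, (R1) also gives the assertion about the maximum.

*(b) implies (a).* This is Slutsky's theorem.

*(a) implies (c).* If $\sum_jP(X_{nj}\ne0)\le1/4$, then $P(T_n=0)\ge3/4$, which is impossible for large $n$. By continuity we can therefore choose $c_n>0$ with $\sum_jE\min(1,X_{nj}^2/c_n^2)=1/4$. Put $b_n=c_n/2$.

Proposition 2, applied to $X_{nj}/c_n$, gives (R1). The choice of $c_n$ then gives (R2). As above, $V_n/b_n\to1$, so (a) implies $\sum_j\xi_{nj}\Rightarrow N(0,1)$.

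These sums have bounded variances, so their means are bounded. Their fourth central moments are bounded too. By uniform integrability the means tend to zero and the variances tend to one. In view of (R2), these statements are (R3) and (R4). ∎

### B.2 Proof of Proposition 2

#### Passing to a limit

By Lemma 1, every subsequence has a further subsequence along which the following statements hold.

- **(P1)** $m_n$ is bounded.
- **(P2)** There are a number $F\ge0$ and a measure $\nu$ on $\mathbb R\setminus\{0\}$, with $\int\min(1,z^2)\,d\nu<\infty$, such that
$$\sum_jEg(X_{nj})\to\ell F+\int g\,d\nu$$
for every bounded continuous $g$ with $g(z)/z^2\to\ell$ as $z\to0$.
- **(P3)** $(S_n,V_n)\Rightarrow(S,V)$, where $V>0$ and $T=S/V\sim N(0,1)$.

For (P2), take a weak limit of the tight finite measures $\min(1,z^2)\sum_jP(X_{nj}\in dz)$, and let $F$ be its mass at zero.

It suffices to prove that $\nu=0$. Indeed, (P2) with $g(z)=\min(1,z^4/\varepsilon^4)$ then gives the conclusion. We use only (P1)–(P3), which are preserved when all terms are multiplied by a positive constant.

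For $t>0$ we have $e^{\theta z-tz^2}\le1+\theta z\mathbf 1\{|z|\le1\}+C_{\theta,t}\min(1,z^2)$. By independence, $Ee^{\theta S_n-tV_n^2}$ is bounded in $n$. Applying this bound at $(2\theta,2t)$ gives uniform integrability, so

$$Ee^{\theta S_n-tV_n^2}\to Ee^{\theta S-tV^2}.\tag{6}$$

These functions of $(\theta,t)$ are convex, so the convergence is uniform on compact subsets of $\mathbb R\times(0,\infty)$. Moreover $\theta S-tV^2\le\theta^2T^2/(4t)$, and hence

$$Ee^{\theta S-tV^2}\le\{1-\theta^2/(2t)\}^{-1/2}\qquad(2t>\theta^2).\tag{7}$$

#### Step 1: The denominator consists of small terms

For an integer $x\ge2$, put

$$q=\frac{e^{-x^2/2}}{7x},\qquad\Omega_n=\sum_j\omega(xX_{nj}/V_n).$$

**Lemma 2.** *For every sufficiently large integer $x$, and all $n$ large enough depending on $x$,*

$$P(V_n>0,\ \Omega_n\le x)\ge q/4 .$$

*Proof.* Let $A_\pm=\{\pm T_n\ge x\}$. The normal tail at $x$ exceeds $q$, so $P(A_\pm)\ge q$ for large $n$.

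Take a conditional median of $V_n$ given each of these events. Changing the signs of all terms if necessary, assume that the median $w_0$ given $A_-$ is the smaller one. Then

$$P(A_-,\ V_n\le w_0)\ge q/2,\qquad P(A_+,\ V_n\ge w_0)\ge q/2.\tag{8}$$

By (P3) there are $0<w_-<w_+<\infty$, depending on $x$ but not on $n$, such that for large $n$ we have $w_0\ge w_-$ and $P(V_n>w_+)\le q/8$.

*Choice of parameters.* Fix $w\in[w_0,w_+]$. Split $[0,w]$ into $x$ intervals of equal length. By (8), there is $w'\in[0,w]$ such that

$$D_-=A_-\cap\{V_n\le w,\ |V_n-w'|\le w/x\}$$

has probability at least $q/(2x)$. Also let $D_+(w)=A_+\cap\{w\le V_n\le w(1+1/x)\}$. Put $\rho=w^2+w'^2\in[w^2,2w^2]$ and

$$\theta=\frac{x(w-w')}\rho,\qquad\delta=\frac{x(w+w')}\rho,\qquad t=\frac{\theta^2}2+\frac1\rho .$$

In the notation of Proposition 3,

$$\theta+\delta=\frac{2xw}\rho,\qquad\theta-\delta=-\frac{2xw'}\rho,\qquad r=\frac{x^2+1}\rho .$$

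Since $\theta^2\le x^2/\rho$, the right side of (7) is at most $\sqrt{(x^2+2)/2}<x$. The pairs $(\pm\theta,t)$ range over a compact set that does not depend on $n$. By (6), for large $n$ the right side of (3) is therefore at most $x^2$, uniformly in $w$ and $w'$.

On $D_-$,

$$(\theta-\delta)S_n-rV_n^2\ge\frac{x^2}\rho\{w'^2-(V_n-w')^2\}-\frac{V_n^2}\rho\ge\frac{x^2w'^2}\rho-2 .$$

Since $W\ge0$, inequality (3) yields

$$E\,e^{(\theta+\delta)S_n-rV_n^2+W}\le\frac{2x^3}q\,e^{2-x^2w'^2/\rho}.\tag{9}$$

On $D_+(w)$ the same calculation gives $(\theta+\delta)S_n-rV_n^2\ge x^2w^2/\rho-5$. There we also have $\delta\ge x/w\ge x/V_n$, so $W\ge\Omega_n$.

Let $\widetilde P$ be the product probability measure obtained by reweighting the law of each term by

$$h(z)=\exp\{(\theta+\delta)z-rz^2+\omega(\delta z)/2\}$$

and normalizing. The total normalizing constant is at most the left side of (9). Consequently

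$$
\begin{aligned}
P(D_+(w),\ \Omega_n>x)&\le e^{5-x^2w^2/\rho-x/2}\,E\Big[\prod_jh(X_{nj});\ V_n\ge w\Big]\\
&\le Cx^3q^{-1}e^{-x^2-x/2}\,\widetilde P(V_n\ge w)\\
&\le Cx^5e^{-x/2}\,q\,\widetilde P(V_n\ge w).
\end{aligned}\tag{10}
$$

*Summing over scales.* The last factor in (10) lets us sum over $w$, however widely $V_n$ is spread. Write $u=xz/w$. We have

$$|\theta+\delta|\le\frac{2x}w,\qquad\frac{x^2}{2w^2}\le r\le\frac{2x^2}{w^2},\qquad0\le\omega(\delta z)\le rz^2 .$$

Therefore

$$h(z)\le e^{2|u|-u^2/4}\le e^8e^{-u^2/8},\qquad h(z)\ge e^{-4}\quad\text{if }|u|\le1.$$

Let $\widehat P$ be the product measure obtained with weights $e^{-u^2/8}$, and put $u_j=xX_{nj}/w$. We claim that

$$\widetilde E\min(1,u_j^2)\le2e^{12}\,\widehat E\min(1,u_j^2).$$

If $\widehat P(|u_j|\le1)<1/2$, the right side exceeds one. Otherwise $Eh(X_{nj})\ge\frac12e^{-4}Ee^{-u_j^2/8}$, and the claim follows from the upper bound on $h$.

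Put $\psi(s)=-\log Ee^{-sV_n^2}$, an increasing concave function with $\psi(0)=0$. The event $V_n\ge w$ implies $\sum_j\min(1,u_j^2)\ge1$. Hence, with $s=x^2/(8w^2)$,

$$\widetilde P(V_n\ge w)\le C\,\widehat E\sum_ju_j^2=8C\,s\,\psi'(s).$$

Apply this to $w_k=w_0(1+1/x)^k$, for all $k\ge0$ with $w_k\le w_+$, and let $s_k=x^2/(8w_k^2)$. Since $s_k-s_{k+1}\ge s_k/x$, concavity and (8) give

$$\sum_ks_k\psi'(s_k)\le x\,\psi(s_0)\le x\{x^2/8+\log(2/q)\}\le Cx^3 .$$

The events $D_+(w_k)$ cover $A_+\cap\{w_0\le V_n\le w_+\}$, which has probability at least $3q/8$. By (10), the part of this event with $\Omega_n>x$ has probability at most $Cx^8e^{-x/2}q$, where $C$ is an absolute constant. For large $x$ this is at most $q/8$. ∎

#### Step 2: The denominator is bounded away from zero

For $y>0$, define

$$R(y)=\int\min(y^2,z^2)\,d\nu(z),\qquad K(y)=F+R(y),\qquad B(y)=K(y)/y^2 .$$

The function $K$ is nondecreasing, with limit $F$ as $y\to0$. The function $B$ is continuous and nonincreasing, with limit zero as $y\to\infty$.

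**Lemma 3.** *We have $F>0$ and $\liminf_{y\to0}R(y)/y^{1/5}<\infty$.*

*Proof.* Let $x$ be a large integer, and fix $y$ with $B(y)\le(2x)^{5/2}$. The sum

$$\Sigma_y=\sum_j\min(1,X_{nj}^2/y^2)$$

has independent terms in $[0,1]$, and its mean tends to $B(y)<6x^{5/2}$. By Bernstein's inequality, for large $n$,

$$|\Sigma_y-B(y)|\le6x^{9/4}\tag{11}$$

outside an event of probability $2e^{-x^2}$. Since $4e^{-x^2}<q/8$ for large $x$, Lemma 2 gives an event of probability at least $q/8$ on which $V_n>0$, $\Omega_n\le x$, and (11) holds for any two prescribed values of $y$.

On this event, the set $J=\{j:|X_{nj}|>y\}$ has at most $\Sigma_y\le12x^{5/2}$ elements. Put $u_j=xX_{nj}/V_n$. The bound $\min(u^2,u^4)\le C\omega(u)$ and the Cauchy–Schwarz inequality give

$$\sum_{j\in J}u_j^2\le C\big(\Omega_n+\sqrt{|J|\,\Omega_n}\big)\le Cx^{7/4}.$$

Equivalently, $\sum_{j\in J}X_{nj}^2\le Cx^{-1/4}V_n^2$. Thus

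$$(1-Cx^{-1/4})V_n^2\le y^2\Sigma_y\le V_n^2.\tag{12}$$

Suppose first that $B$ is bounded. Fix one large $x$ for which every $y>0$ is admissible. Then (12) and (P3) give $P(V^2\le24x^{5/2}y^2)\ge q/8$ for all $y>0$. This contradicts $V>0$.

So $B$ is unbounded, and we can choose $y_x\to0$ with $B(y_x)=x^{5/2}$. Apply (11) and (12), at level $x$, to both $y_x$ and $y_{2x}$. On a common event of positive probability, each of $K(y_x)$ and $K(y_{2x})$ equals $V_n^2\{1+O(x^{-1/4})\}$. The constants are absolute, so

$$K(y_{2x})\ge(1-Cx^{-1/4})K(y_x)$$

for all large integers $x$. Iterating along $x,2x,4x,\dots$ gives

$$F\ge(1-Cx^{-1/4})K(y_x)>0 .$$

It follows that $R(y_x)=O(x^{-1/4})$. Since $y_x=\sqrt{K(y_x)}\,x^{-5/4}\ge\sqrt F\,x^{-5/4}$, we obtain $R(y_x)=O(y_x^{1/5})$. ∎

#### Step 3: The denominator is minimal in the tails

Rescale all terms so that $F=1$.

**Lemma 4.** *We have $V\ge1$ almost surely. For each $\varepsilon\in(0,1/2]$,*

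$$\limsup_{x\to\infty}\,x^{-2}\log P(|T|>x,\ V>1+\varepsilon)\le-(1+\varepsilon)^2/2 .$$

*Proof.* The sum $\sum_j\min(y^2,X_{nj}^2)$ is at most $V_n^2$. Its mean tends to $K(y)\ge1$, and its variance is at most $y^2$ times its mean. Letting $n\to\infty$ and then $y\to0$ proves $V\ge1$.

Fix $\eta\in(0,1)$ and put $y=\eta/x$. Let $L_n$ count the terms with $|X_{nj}|>y$, and let $U_n$ be the sum of the remaining terms. By (P1), (P2) and dominated convergence, as $x\to\infty$,

$$
\begin{aligned}
\limsup_nEL_n&\le\int\min(1,z^4/y^4)\,d\nu\le R(y)/y^2=o(x^2),\\
\limsup_n|EU_n|&\le\sup_n|m_n|+\int\min(1,|z|,|z|^3/y^2)\,d\nu=o(x),\\
\limsup_n\operatorname{Var}U_n&\le K(y)=1+o(1).
\end{aligned}
$$

For the second line, $y\min(1,|z|,|z|^3/y^2)$ is at most $\min(1,z^2)$ when $y\le1$, and it tends to zero pointwise.

The Chernoff bound $P(L_n\ge a)\le(e\,EL_n/a)^a$ shows that $\limsup_nP(L_n\ge\eta^2x^2)$ is eventually smaller than $e^{-Mx^2}$, for any fixed $M$.

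Since $|S_n-U_n|\le V_n\sqrt{L_n}$, the conditions $|T_n|>x$, $V_n>1+\varepsilon$ and $L_n<\eta^2x^2$ together imply $|U_n|\ge(1-\eta)(1+\varepsilon)x$. Each term of $U_n$ lies within $2y$ of its mean. By Bernstein's inequality, the limit superior in $n$ of the probability of this last event is at most

$$2\exp\left\{-x^2\left(\frac{(1-\eta)^2(1+\varepsilon)^2}{2(1+4\eta/3)}-o(1)\right)\right\}.$$

The set $\{|s|>xv,\ v>1+\varepsilon\}$ is open, so these bounds pass to $(S,V)$. Now let $\eta\to0$. ∎

#### Completion of the proof

Suppose that $\nu\ne0$, so that $R(y)>0$ for all $y>0$. For $\varepsilon\in(0,1/2]$, put

$$M_\varepsilon(\lambda)=E\exp\{\lambda S-(1-\varepsilon)\lambda^2V^2/2\}.$$

We derive incompatible bounds on $M_\varepsilon(\lambda)M_\varepsilon(-\lambda)$.

*Upper bound.* There is a sequence $\lambda\to\infty$ along which

$$R\big(1/(2\lambda)\big)\le2^{-1/10}R(1/\lambda).$$

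Otherwise, iteration and monotonicity would give $R(y)\ge cy^{1/10}$ near zero for some $c>0$, contrary to Lemma 3. Put

$$\beta(\lambda)=\int\min(1,\lambda^2z^2)\,d\nu=\lambda^2R(1/\lambda),\qquad c_0=1-2^{-1/10}.$$

Along this sequence,

$$\nu\{|\lambda z|>1/2\}\ge\int\big[\min(1,\lambda^2z^2)-\min(1/4,\lambda^2z^2)\big]\,d\nu\ge c_0\beta(\lambda).\tag{13}$$

Let $g_\varepsilon(u)=\cosh(u)\,e^{-(1-\varepsilon)u^2/2}-1$. Then $g_0=e^{-\omega}-1$, and $g_\varepsilon(u)-g_0(u)\le\frac\varepsilon2u^2\cosh(u)e^{-u^2/4}$. Hence, with $c_1=1-e^{-\omega(1/2)}>0$ and an absolute constant $C_1$,

$$g_\varepsilon(u)\le C_1\varepsilon\min(1,u^2)-c_1\mathbf 1\{|u|>1/2\}.$$

Fix $\varepsilon\in(0,1/2]$ with $C_1\varepsilon\le c_0c_1/2$. By (13), for $\lambda\ge1$ along the sequence,

$$\int g_\varepsilon(\lambda z)\,d\nu\le-\gamma,\qquad\gamma=c_0c_1\beta(1)/2>0 .$$

For each term $X=X_{nj}$, the inequality of arithmetic and geometric means gives

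$$Ee^{\lambda X-(1-\varepsilon)\lambda^2X^2/2}\cdot Ee^{-\lambda X-(1-\varepsilon)\lambda^2X^2/2}\le\{1+Eg_\varepsilon(\lambda X)\}^2\le e^{2Eg_\varepsilon(\lambda X)}.$$

Multiply over $j$ and let $n\to\infty$, using (6) and (P2). Since $g_\varepsilon(\lambda z)/z^2\to\varepsilon\lambda^2/2$ as $z\to0$, and $F=1$, we obtain

$$M_\varepsilon(\lambda)M_\varepsilon(-\lambda)\le e^{\varepsilon\lambda^2-2\gamma}\tag{14}$$

along the sequence.

*Lower bound.* Let $G_\lambda=\{|T-\lambda|\le\sqrt\lambda,\ V\le1+\varepsilon\}$. For large $\lambda$, on this event $T\ge(1-\varepsilon/2)\lambda$ and $V\ge1$. Therefore

$$
\begin{aligned}
&\lambda S-(1-\varepsilon)\lambda^2V^2/2-\{\lambda T-(1-\varepsilon)\lambda^2/2\}\\
&\qquad=\lambda(V-1)\{T-(1-\varepsilon)\lambda(V+1)/2\}\ge0 .
\end{aligned}
$$

It follows that

$$M_\varepsilon(\lambda)\ge e^{\varepsilon\lambda^2/2}\,E\big[e^{\lambda T-\lambda^2/2};\ G_\lambda\big].$$

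Because $T$ is standard normal, $E[e^{\lambda T-\lambda^2/2};\,|T-\lambda|\le\sqrt\lambda]\to1$. The contribution from $V>1+\varepsilon$ is at most

$$e^{\lambda^2/2+\lambda^{3/2}}P(T\ge\lambda-\sqrt\lambda,\ V>1+\varepsilon),$$

which tends to zero by Lemma 4. The same argument applies to $-S$. Hence

$$M_\varepsilon(\lambda)M_\varepsilon(-\lambda)\ge e^{\varepsilon\lambda^2}\{1-o(1)\}\qquad(\lambda\to\infty).$$

This contradicts (14). Thus $\nu=0$. ∎

### B.3 Proof of Proposition 3

For every real $z$,

$$e^{(\theta\pm\delta)z-rz^2+\omega(\delta z)}=e^{\theta z-tz^2}\{1\pm\tanh(\delta z)\}.$$

For a single term $X_j$, the two expectations therefore have the form $A_j+B_j$ and $A_j-B_j$, where $A_j=Ee^{\theta X_j-tX_j^2}$ and $|B_j|\le A_j$. Their product lies in $[0,A_j^2]$. Multiplying over $j$ and using independence proves (3). ∎

### B.4 Proof of Proposition 4

We label the arms so that $N_1\le N_0$; the argument is the same when their roles are reversed. Let $S_N$ and $V_N^2$ refer to the companion array, and put

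$$\bar a_i=a_i(1)\mathbf 1\{|a_i(1)|\le1\},\qquad\mu_N=p_1\sum_i\bar a_i .$$

**Lemma 5 (Coupling).** *Suppose that $N_1\to\infty$, that $\sum_iE\min(1,X_{Ni}^2)$ and $\mu_N$ are bounded, and that $|a_i(0)|\le1$ for all $i$. The experiment and its companion array can be coupled so that*

$$\hat\tau-\tau=S_N+o_P(1),\qquad\hat v=V_N^2+o_P(1+V_N^2).$$

*Proof.* Assign independent uniform numbers to the units. In the experiment, treat the $N_1$ units with the smallest numbers. In the companion array, treat the units whose numbers are at most $p_1$.

Let $\mathcal D$ be the set on which the assignments differ. All its units differ in the same direction. Given its size, $\mathcal D$ is a uniformly random subset, and $E|\mathcal D|^2\le N_1$. So $P(i\in\mathcal D)\le p_1/\sqrt{N_1}$, and

$$E\sum_{i\in\mathcal D}\sum_{z}\min\{1,a_i(z)^2\}\le C/\sqrt{N_1}.\tag{15}$$

In particular, with probability tending to one, $\mathcal D$ contains no unit with $|a_i(1)|>1$.

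Let $A_z$ and $Q_z$ be the sum and the sum of squares of $a_i(z)$ over experimental arm $z$. Then

$$\hat\tau-\tau=A_1+A_0,\qquad\hat v=\sum_z\frac{N_z}{N_z-1}\Big(Q_z-\frac{A_z^2}{N_z}\Big).\tag{16}$$

By (15), $Q_1+Q_0=V_N^2+o_P(1)$.

Put $d_i=\bar a_i-a_i(0)$, whose population average is $\mu_N/N_1$. With probability tending to one, $A_1+A_0-S_N=\pm\sum_{i\in\mathcal D}d_i$. The variance formula for sampling without replacement gives

$$E\Big(\sum_{i\in\mathcal D}d_i\Big)^2\le E|\mathcal D|^2\,\frac{\mu_N^2}{N_1^2}+\frac{E|\mathcal D|}N\sum_id_i^2\le\frac{\mu_N^2}{N_1}+\frac C{\sqrt{N_1}}\to0 .$$

Finally, $A_0$ has mean zero and bounded variance. The truncated part of $A_1$ has mean $\mu_N$ and bounded variance. The remaining part has $O_P(1)$ terms, so it is $O_P(\sqrt{Q_1})$. Thus $A_z^2=O_P(1+Q_1)$ for both arms, and (16) gives the assertion about $\hat v$. ∎

*(a) implies (c).* If $\sum_iP(X_{Ni}\ne0)\le1/4$, then $P(T_N^{\rm exp}=0)\ge3/4$. For large $N$ we can therefore rescale the outcomes so that $\sum_iE\min(1,X_{Ni}^2)=1/4$. Since $p_0\ge1/2$, all $|a_i(0)|$ are then less than one.

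With probability at least $3/4$, no treated unit has $|a_i(1)|>1$. On that event, (16) gives $\hat\tau-\tau=\mu_N+O_P(1)$ and $\hat v=O_P(1)$. Tightness of $T_N^{\rm exp}$ shows that $\mu_N$ is bounded.

Lemma 5 now verifies (2) with $S_N^*=\hat\tau-\tau$ and $V_N^*=\sqrt{\hat v}$. Proposition 2 gives $\sum_iP(|X_{Ni}|>\varepsilon)\to0$ for all $\varepsilon>0$, and hence $V_N^2\to1/4$ in probability. So $S_N/V_N\Rightarrow N(0,1)$, and the companion array is regular by Proposition 1.

*(c) implies (b).* Rescale so that $b_N=1$. By (R1) and $p_0\ge1/2$, eventually $|a_i(0)|\le1$ for all $i$. Since $\sum_ia_i(0)=0$, condition (R3) says that $\mu_N\to0$. Conditions (R1) and (R2) give the remaining hypothesis of Lemma 5. That lemma and Proposition 1 yield (b).

*(b) implies (a).* This is Slutsky's theorem.

*Bounded allocation ratios.* If $p_1$ is bounded away from zero and one, (R1) is equivalent to $\max_{i,z}|a_i(z)|/b_N\to0$. Truncation then has no effect, and

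$$\sum_iEX_{Ni}=0,\qquad\sum_iEX_{Ni}^2=\frac{\sigma_1^2}{N_1}+\frac{\sigma_0^2}{N_0},\qquad\sum_i(EX_{Ni})^2=\frac{\sigma_\tau^2}N .$$

So (R3) is automatic, and (R2) fixes $b_N^2$ up to asymptotic equivalence, at order $(\sigma_1^2+\sigma_0^2)/N$. Conditions (R1) and (R4) become the two parts of (4). ∎

### B.5 Proof of Proposition 5

Sufficiency of the stated scaling follows from Slutsky's theorem. For necessity, it is enough to show that every subsequence has a further subsequence along which $\hat v/b_N^2\to1$ in probability for some constants $b_N$. A median of $\hat v$ then serves as $b_N^2$ along the whole sequence. We may therefore assume that $f\to f_0\in[0,1]$.

If $f_0=0$, apply Proposition 4 with $Y_i(1)=Y_i$ and $Y_i(0)=0$.

If $f_0=1$, the unsampled units carry an expected fraction $1-f\to0$ of the population sum of squares. Also $nE(\bar y-\bar Y)^2$ is a vanishing fraction of that sum. Thus $s^2$ divided by the population variance tends to one in probability.

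Now let $0<f_0<1$. Put $a_i=(Y_i-\bar Y)/n$, and rescale so that $\sum_ia_i^2=1/4$. The companion terms are $a_iI_i$, where the $I_i$ are independent Bernoulli$(f)$ variables. Lemma 5 applies, with the arms relabeled if necessary, because no truncation occurs and $\sum_ia_i=0$. By Lemma 1, along a subsequence $(S_N,V_N)\Rightarrow(S,V)$, where $V>0$ and $S/V\sim N(0,1-f_0)$.

For $t>0$, reweighting by $e^{-tV_N^2}$ leaves the $I_i$ independent, with success probabilities

$$\pi_i=\frac{fe^{-ta_i^2}}{1-f+fe^{-ta_i^2}}\le f .$$

A second moment is at least the corresponding variance, so

$$E\big[\{S_N^2-(1-f)V_N^2\}e^{-tV_N^2}\big]\ge Ee^{-tV_N^2}\sum_ia_i^2\pi_i(f-\pi_i).$$

The left side converges, because $V_N$ is bounded and $S_N$ has bounded fourth moments. If $\max_i|a_i|$ had a positive subsequential limit, we would obtain

$$E\big[\{S^2-(1-f_0)V^2\}e^{-tV^2}\big]>0\qquad\text{for all }t>0 .$$

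Integrating over $t$ would give $E(S/V)^2>1-f_0$, a contradiction.

Hence $\max_i|a_i|\to0$. It follows that $V_N^2\to f_0/4$, and Lemma 5 gives $\hat v\to f_0(1-f_0)/4$ in probability. This proves necessity, including the condition on the maximum when $f$ is bounded away from zero and one.

Conversely, under that condition, Lyapunov's theorem gives $S_N\Rightarrow N(0,f_0(1-f_0)/4)$ and $V_N^2\to f_0/4$ along every subsequence with $f\to f_0$. Lemma 5 then gives the standard normal limit of the studentized mean. ∎
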